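# A Beauville–Voisin theorem for Calabi–Yau Fano schemes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let X be the variety of r-planes in a cubic hypersurface, in the dimension for which X is Calabi–Yau. For every r ≥ 2 we prove Voisin's conjecture that the zero-cycles built from divisors and Chern classes of X are multiples of a single point class. We prove that the Voisin self-map acts on zero-cycles of degree zero by (−2)^{r+1}, as the generalized Bloch conjecture predicts, and that its fixed and indeterminacy loci are constant cycle subvarieties. More generally, we prove Voisin's conjecture, and the generalized Bloch conjecture for generically defined self-correspondences, for Calabi–Yau Fano schemes of complete intersections having an equation of degree at least three. The main tool is a vanishing theorem for cycles of small dimension on arbitrary Fano schemes.

## 1. Introduction

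We work over ℂ.

### Previous results

On a projective K3 surface, all points on rational curves have the same class, and products of divisors and the second Chern class are multiples of it [BV]. Voisin conjectured the following analogue; see [Bai, Conjecture 1.1].

**Voisin's conjecture.** *On a strict Calabi–Yau manifold X, the zero-cycles that are polynomials in divisors and Chern classes span a one-dimensional subspace of $CH_0(X)_{\mathbb Q}$.*

Voisin [V3] and Fu [Fu] proved a stronger statement for general Calabi–Yau hypersurfaces and complete intersections in projective space. Bazhov [Baz] proved the conjecture for general anticanonical hypersurfaces of homogeneous varieties. It is also known for special constructions such as Cynk–Hulek varieties [LV].

Voisin [V1] observed that the variety X of r-planes in a general cubic in $\binom{r+3}{2}$ variables has trivial canonical bundle and carries a rational self-map Ψ. The map sends an r-plane P to its residual in the unique (r+1)-plane tangent to the cubic along P. For r = 1, X is the Beauville–Donagi hyper-Kähler fourfold, whose Chow ring is studied in [V2, SV].

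Bai [Bai] studied r ≥ 2. He proved that Ψ multiplies the holomorphic volume form by $(-2)^{r+1}$. He conjectured that $\Psi_*=(-2)^{r+1}$ on zero-cycles of degree zero and that the fixed locus is a constant cycle subvariety, and he proved both statements for r = 2. Voisin's conjecture remained open for these manifolds for every r ≥ 2. For r = 2, Bai reduced it to his Question 1: is the indeterminacy locus of Ψ a constant cycle subvariety?

We settle all these problems for every r.

### Notation

Let V be a vector space of dimension n. Fix a multidegree $\mathbf d=(d_1,\dots,d_s)\ne(2)$ with all $d_a\ge2$. For a vector space or bundle U, put
$$\mathcal E(U)=\bigoplus_a \operatorname{Sym}^{d_a}U^\vee .$$
Fix $f\in\mathcal E(V)$. Let $G_j=\operatorname{Gr}(j,V)$, with Plücker class h, and let $F_j\subset G_j$ be the Fano scheme defined by $f|_U=0$. **The index is the vector space dimension.** Thus $F_0$ is a point, $F_1=\{f=0\}\subset\mathbb P(V)$, and the r-planes form $F_{r+1}$. Put
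$$\epsilon_j=\sum_a\binom{j+d_a-1}{d_a},\qquad t_j=\epsilon_{j+1}-\epsilon_j=\sum_a\binom{j+d_a-1}{j}.$$
The expected dimension of $F_j$ is $j(n-j)-\epsilon_j$. If $F_k$ is smooth of the expected dimension, its canonical class is $(t_k-n)h$. The Calabi–Yau condition is therefore $n=t_k$.

Let $\mathcal X\to\mathcal B\subset\mathcal E(V)$ be the family of those $F_k$ that are smooth of the expected dimension. A class on $F_k\times F_k$ is *generically defined* if it is the restriction of a class on $\mathcal X\times_{\mathcal B}\mathcal X$.

### New results

**Theorem A.** *Let $k\ge2$ and $n=t_k$. Assume that some $d_a\ge3$ and that $(k,\mathbf d)\neq(2,(3))$. Suppose $X=F_k$ is smooth of the expected dimension N. Then X has a point whose class $o\in CH_0(X)$ satisfies (1) and (2) below, and (3) holds.*

1. *For every divisor D and every one-cycle C, we have $D\cdot C\in\mathbb Z o$. Every point on a rational curve has class o.*
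2. *The image of $CH^N(G_k)\to CH_0(X)$ lies in $\mathbb Zo$. So does every zero-cycle that is a product of divisors and Chern classes. In particular, Voisin's conjecture holds for X.*
3. *If a generically defined $\Gamma\in CH^N(X\times X)_{\mathbb Q}$ acts on $H^{N,0}(X)$ by λ, then it acts on zero-cycles of degree zero by λ.*

**Theorem B.** *Let $r\ge2$, and let X be the variety of r-planes in a general cubic in $\binom{r+3}2$ variables.*

1. *We have $\Psi_*o=o$, and $\Psi_*z=(-2)^{r+1}z$ for every $z\in CH_0(X)$ of degree zero.*
2. *Every point of the indeterminacy locus of Ψ, and of the closure of its fixed locus, has class o.*
3. *For all $i\geq 1$, $\gamma\in CH^i(G_{r+1})$ and $W\in CH_i(X)$, we have $\gamma\cdot W\in\mathbb Zo$.*

The method also determines small Chow groups of arbitrary Fano schemes. Put
$$\delta(j,l)=l(n-l)-(\epsilon_{j+l}-\epsilon_j)=\sum_{m=j}^{j+l-1}(n-t_m)-l^2. \tag{1}$$

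**Theorem C.** *Let f be arbitrary, $k\ge1$ and $i\ge0$. Suppose that*
$$\delta\big(j,\;k-j+1+\lfloor i/j\rfloor\big)\ge0\qquad\text{for }1\le j\le k .$$
*Then $CH_i(F_k)_{\mathbb Q}\to CH_i(G_k)_{\mathbb Q}$ is an isomorphism. The hypothesis holds whenever $n>t_{k+i}$.*

Debarre and Manivel proposed such a statement for large n and proved it for $i\le1$ [DM, introduction and §6]. For k = 1 and one equation, our bound is that of Otwinowska [O]; see also [ELV, HI]. Bai's theorem on one-cycles of the variety of lines of a cubic eightfold [Bai, §3.2] is another special case.

Some exclusions in Theorem A are necessary. Part (3) fails for the Beauville–Donagi fourfold [SV], and for two quadrics X is an abelian variety. We do not treat intersections of three or more quadrics in Theorem A, nor Voisin's conjecture for arbitrary Calabi–Yau manifolds.

### Method

We study all the $F_j$ together. Incidence gives operators that raise and lower j. Call a cycle *primitive* if all lowering operators kill it. We show that raising a primitive cycle and lowering it again multiplies it by an explicit Chern class integral (§3). For a cycle of small dimension, the intermediate class has negative dimension, and this forces vanishing (§4). In the Calabi–Yau case, it follows that every zero-cycle of degree zero is primitive.

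The stratification in §3 follows the technique of Voisin [V5] and Bai [Bai, Theorem 3.1]. Recovering cycles from linear spaces goes back to [ELV, O], and lines play a related role in [V3, Fu].

Besides intersection theory [F], we use the following results.

* **Nonemptiness** [DM, Theorem 2.1 and the remark before it]. If the expected dimension of $F_j$ is nonnegative, then $F_j\neq\emptyset$, and for general f it is smooth of that dimension. This uses $\mathbf d\ne(2)$.
* **Lefschetz theorem** [DM, Theorem 3.4]. If $F_k$ is smooth of the expected dimension N, then $H^i(G_k,\mathbb Q)\to H^i(F_k,\mathbb Q)$ is bijective for $i<\min(N,\,n-2k+1-s)$.
* **Roitman's theorem** [R]. If X is smooth projective with trivial Albanese variety, then $CH_0(X)$ is torsion-free.
* **The Mumford–Roitman theorem** [V4, Chapter 10]. A correspondence between smooth projective varieties that kills zero-cycles of degree zero kills holomorphic forms of positive degree.

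From now on Chow groups have rational coefficients. Roitman's theorem will give the integral statements.

## 2. Raising and lowering operators

In §§2–4, f is arbitrary, and the $F_j$ may be singular or have excess dimension.

We use the same letter for a subspace and the corresponding tautological bundle. We write e for the top Chern class and $\Lambda_j=\mathbb Q[c_1,\dots,c_j]$ for the ring of characteristic classes in rank j. The Chow ring of a flag variety is generated by tautological Chern classes, so it acts on the Chow groups of any scheme mapping to that variety.

A section of a vector bundle E on a scheme M, with zero scheme $\iota:M_0\hookrightarrow M$, defines a localized top Chern class $0^!:CH_*(M)\to CH_*(M_0)$. It commutes with proper push-forward, flat pull-back, Chern classes and refined Gysin maps. Both $\iota_*0^!$ and $0^!\iota_*$ are cap product with $e(E)$ [F, Chapter 6 and §14.1].

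We also use the following base change rules. Let $g:M\to M'$ be a morphism of smooth projective varieties over a smooth variety Q, with M and M′ smooth over Q. For any $Q'\to Q$ and $w\in CH_*(Q')$, write $w_M$ for the flat pull-back of w to $M\times_QQ'$. Then
$$g^!w_{M'}=w_M,\qquad g_*(\alpha\cap w_M)=g_*\alpha\cap w_{M'}\quad(\alpha\in CH^*(M)). \tag{2}$$
These follow from functoriality of Gysin maps and the projection formula for refined products [F, §§6.6 and 8.1].

For $i\le j$, let $G_{i,j}$ be the variety of flags $A\subset U\subset V$ of dimensions i and j. Define
$$P_{i,j}=\{A\subset U: A\in F_i\},\qquad F_{i,j}=\{A\subset U:U\in F_j\}.$$
The projections $p:P_{i,j}\to F_i$ and $q:F_{i,j}\to F_j$ are Grassmann bundles. Put
$$\mathcal E(U,A)=\ker\big(\mathcal E(U)\to\mathcal E(A)\big).$$
The inclusion $\iota:F_{i,j}\hookrightarrow P_{i,j}$ is the zero scheme of the section $f|_U$ of $\mathcal E(U,A)$. For $\alpha\in CH^*(G_{i,j})$, define
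$$L_i^\alpha:CH_*(F_j)\to CH_*(F_i),\qquad L_i^\alpha W=p_*\iota_*(\alpha\cap q^*W),$$
$$R_j^\alpha:CH_*(F_i)\to CH_*(F_j),\qquad R_j^\alpha W=q_*(\alpha\cap 0^!p^*W).$$
The subscript indicates the target, and we omit the superscript when α = 1. The operator $L_i^\alpha$ changes dimension by $i(j-i)-\deg\alpha$.

**Definition.** For $j\ge1$, a class $W\in CH_*(F_j)$ is *primitive* if $L_i^\alpha W=0$ for all $0\le i<j$ and all α.

**Lemma 2.1.** *Let $W\in CH_*(F_k)$ and $1\le j\le k$. If $L_i^\alpha W=0$ for all $i<j$ and all α, then every $L_j^\alpha W$ is primitive.*

*Proof.* By flat base change, $L_i^\beta L_j^\alpha W$ is computed on flags $A\subset U\subset T$ with $T\in F_k$. Push forward first along the Grassmann bundle π that forgets U. This gives $L_i^\beta L_j^\alpha W=L_i^{\pi_*(\alpha\beta)}W=0$. ∎

**Lemma 2.2.** *Let $W\in CH_*(F_j)$ be primitive, and let $J_W\subset\Lambda_j$ be its annihilator. Let $i<j$, and let π denote the Grassmann bundle $\operatorname{Gr}(i,U)$. For every polynomial α in the Chern classes of A and U, the universal polynomial*
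$$\pi_*\big(\alpha\, e(\mathcal E(U,A))\big)\in\Lambda_j$$
*belongs to $J_W$.*

*Proof.* Primitivity gives $p_*(\beta\cap\iota_*q^*W)=0$ for all β. By the basis and duality theorems for Grassmann bundles [F, §14.6], $\iota_*q^*W=0$. Applying $0^!$ gives $e(\mathcal E(U,A))\cap q^*W=0$ on $F_{i,j}$. Now multiply by α and apply $q_*$. ∎

For flags $U\subset T$ of dimensions j and j+l, put $S=T/U$. We regard $\Lambda_j\otimes\Lambda_l$ as the polynomial ring in the Chern classes of U and S. Let
$$\int_{G_l}:\Lambda_j\otimes\Lambda_l\to\Lambda_j$$
be the $\Lambda_j$-linear map that treats S as the tautological subbundle on $G_l$ and takes degrees.

**Lemma 2.3.** *For the projection $p:G_{j,j+l}\to G_j$ and $\nu\in\Lambda_j\otimes\Lambda_l$,*
$$p_*\nu=\int_{G_l}\nu\; e(\operatorname{Hom}(S,U)).$$

*Proof.* The bundle $G_{j,j+l}=\operatorname{Gr}(l,V/U)$ is the zero scheme of the regular section $S\to U$ on $\operatorname{Gr}(l,U\oplus V/U)$. Push-forward from a Grassmann bundle is given by universal formulas in the Chern classes of the underlying vector bundle. The bundle $U\oplus V/U$ has the same rank and Chern classes as the trivial bundle V. ∎

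## 3. Universal correspondences on primitive cycles

Fix $1\le j\le j'\le m\le n$, and let
$$Z=\{(U,U',T):\ U,U'\subset T\subset V\},\qquad(\dim U,\dim U',\dim T)=(j,j',m).$$
Choose a vector space $\hat V\supseteq V$. A hat on a variety of flags means that V is replaced by $\hat V$. The only purpose of $\hat V$ is to remove relations among Chern classes.

Let K be the total space of $\mathcal E(T,U)$ over $\hat Z$. Let $K'\subset K$ be the closed subscheme of forms that also vanish on U′. On $Z_F=Z\times_{G_j}F_j$, the form $f|_T$ defines a morphism $\sigma:Z_F\to K$. On $\sigma^{-1}(K')$, the subspace U′ defines a proper morphism $\pi'$ to $F_{j'}$.

Since K is smooth, the refined product of [F, §8.1] attaches to each $\xi\in CH_*(K')$ an operator
$$\Theta_\xi:CH_*(F_j)\to CH_*(F_{j'}),\qquad \Theta_\xi W=\pi'_*(W_Z\cdot_\sigma\xi).$$
The main example is $\xi=\gamma\cap[B]$, where $\gamma\in CH^*(\hat Z)$ and $B\subset K$ is a vector subbundle contained in K′. Then
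$$\Theta_\xi W=\pi'_*(\gamma\cap0^!W_Z), \tag{3}$$
where $0^!$ is taken for the section $f|_T$ of $K/B$.

Suppose now that $j'=j$, and put $l=m-j$. Let $\Delta=\{U=U'\}\cong\hat G_{j,m}$ be the diagonal in $\hat Z$. If ξ has codimension b in K and $\dim\hat V\ge m+b$, then $CH^b(\Delta)$ is the degree b part of $\Lambda_j\otimes\Lambda_l$. In this case, define $\chi_\xi\in\Lambda_j\otimes\Lambda_l$ to be the image of ξ under
$$CH_*(K')\to CH^*(K)=CH^*(\hat Z)\to CH^*(\Delta).$$
For $\xi=\gamma\cap[B]$, it equals $(\gamma\, e(K/B))|_\Delta$.

**Proposition 3.1.** *Let $\xi\in CH_*(K')$.*

*(a) There is a class $\beta\in CH^*(G_{j,j'})$ such that $\Theta_\xi W=R_{j'}^\beta W$ for every primitive W.*

*(b) If $j'=j$ and $\hat V$ is large as above, then for every primitive W,*
$$\Theta_\xi W=(-1)^{jl}\Big(\int_{G_l}\chi_\xi\Big)\cap W .$$

*Proof.* **Step 1: decomposition of ξ.** For $0\le i\le j$, let
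$$Z_i=\{(A,U,U',T):\ A\subset U\cap U',\ \dim A=i\}.$$
This is a tower of Grassmann bundles over $G_{j,m}$. Let $\rho_i:\hat Z_i\to\hat Z$ forget A, and let $K_i$ and $K_i'$ be the pull-backs of K and K′. Restricting a form to U′ gives a section of $\mathcal E(U',A)$ on $K_i$, with zero scheme $K_i'$. Put
$$\kappa_i=0^![K_i]\in CH_*(K_i').$$

Over the stratum $O_i=\{\dim U\cap U'=i\}\subset\hat Z$, the map $\rho_i$ is an isomorphism from an open subset of $\hat Z_i$. There the restriction $\mathcal E(T,U)\to\mathcal E(U',A)$ is surjective: choose a linear retraction $T\to U'$ that maps U to A, and pull forms back along it.

Hence $K'|_{O_i}$ is a vector bundle over $O_i$, and $\kappa_i$ restricts to its fundamental class. Every class on $K'|_{O_i}$ is therefore the restriction of $\nu\cap\kappa_i$ for some $\nu\in CH^*(\hat Z_i)$. Applying the localization sequence successively for $i=0,\dots,j$ gives
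$$\xi=\sum_{i=0}^j\rho_{i*}(\nu_i\cap\kappa_i),\qquad\nu_i\in CH^*(\hat Z_i). \tag{4}$$

**Step 2: the action of each term.** Apply the first rule in (2) to $\rho_i$, with $Q=\hat G_{j,m}$, $Q'=P_{j,m}$ and $w=p^*W$. It gives $W_Z\cdot_\sigma[K_i]=W_{Z_i}$. So the i-th term of (4) contributes to $\Theta_\xi W$ the push-forward of $0^!(\nu_i\cap W_{Z_i})$. Here $0^!$ is taken for the section $f|_{U'}$ of $\mathcal E(U',A)$.

This bundle and section are pulled back along the proper map
$$\tau:Z_i\times_{G_j}F_j\to P_{i,j'},\qquad(A,U,U',T)\mapsto(A,U').$$
The contribution is thus $q_*0^!\tau_*(\nu_i\cap W_{Z_i})$.

To compute $\tau_*$, first forget T. The push-forward of $\nu_i|_{Z_i}$ to $G_{i,j}\times_{G_i}G_{i,j'}$ has the form $\sum_u\alpha_u\beta_u$, with $\alpha_u\in CH^*(G_{i,j})$ and $\beta_u\in CH^*(G_{i,j'})$. Then forget U. The second rule in (2) and flat base change give
$$\tau_*(\nu_i\cap W_{Z_i})=\sum_u\beta_u\cap p^*L_i^{\alpha_u}W .$$
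The contribution is therefore $\sum_uR_{j'}^{\beta_u}L_i^{\alpha_u}W$.

For primitive W, this vanishes when $i<j$. For $i=j$, it is $R_{j'}^\beta W$, where β is the push-forward of $\nu_j|_{Z_j}$ to $G_{j,j'}$. This proves (a).

**Step 3: computation of the last term.** Let $j'=j$. Then $\hat Z_j=\Delta$, and Step 2 gives $\Theta_\xi W=p_*\nu_j\cap W$, with $p:G_{j,m}\to G_j$.

Push (4) forward to K and restrict to Δ. The normal bundle of Δ is $\operatorname{Hom}(U,S)$, so the term $i=j$ gives $\nu_j\,e(\operatorname{Hom}(U,S))$.

For $i<j$, the class of the i-th term in $CH^*(\hat Z)$ is $\rho_{i*}\big(\nu_i\,e(\mathcal E(U',A))\big)$. The preimage $\rho_i^{-1}(\Delta)$ is the Grassmann bundle $\pi:\operatorname{Gr}(i,U)\to\Delta$. Refined pull-back commutes with push-forward, so this term restricts to
$$\pi_*\big(e(\mathcal E(U,A))\cap\Delta^!\nu_i\big).$$
The class $\Delta^!\nu_i$ lives on a flag variety, so it is a polynomial in the Chern classes of A, U and S. By Lemma 2.2, the term lies in $J_W\otimes\Lambda_l$. We obtain, in the polynomial ring,
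$$\chi_\xi\equiv\nu_j\,e(\operatorname{Hom}(U,S))\pmod{J_W\otimes\Lambda_l}.$$
Since $e(\operatorname{Hom}(S,U))=(-1)^{jl}e(\operatorname{Hom}(U,S))$, Lemma 2.3 gives (b). ∎

## 4. The vanishing theorem

Let $m=j+l\le n$. The natural filtration of $\mathcal E(T,U)$ shows that its top Chern class is
$$\eta_{j,l}=\prod_a\prod_{u=1}^{d_a}e\big(\operatorname{Sym}^{d_a-u}U^\vee\otimes\operatorname{Sym}^uS^\vee\big)\in\Lambda_j\otimes\Lambda_l .$$
This polynomial has degree $\epsilon_{j+l}-\epsilon_j$.

In (3), take B to be the zero section and γ a polynomial in the Chern classes of T. The zero scheme is $F_{j,m}\times_{F_m}F_{j',m}$, and flat base change gives $\Theta_\xi W=L_{j'}(\gamma\cap R_mW)$. For primitive $W\in CH_*(F_j)$, Proposition 3.1 therefore gives
$$L_{j'}(\gamma\cap R_mW)=R_{j'}^\beta W\quad\text{for some }\beta\qquad(j\le j'\le m), \tag{5}$$
$$L_j(\gamma\cap R_mW)=(-1)^{jl}\Big(\int_{G_l}\gamma(U\oplus S)\,\eta_{j,l}\Big)\cap W. \tag{6}$$
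For example, for a cubic threefold with $j=l=1$ and $\gamma=h$, formula (6) gives the classical factor −6 of the cylinder correspondence.

**Theorem 4.1.** *Let $j,l\ge1$ and $\delta=\delta(j,l)\ge0$. There is a nonzero rational number c such that every primitive $W\in CH_i(F_j)$ satisfies*
$$W=c\,L_j(h^\delta\cap R_{j+l}W).$$
*In particular, $W=0$ if $i<jl$.*

*Proof.* We have $l(n-l)\ge\epsilon_{j+l}-\epsilon_j\ge jl$, so $j+l\le n$. Apply (6) with $\gamma=h^\delta$. The integrand has degree $\dim G_l$. The integral is thus a number, and it can be computed with U trivial.

For trivial U, the class $\eta_{j,l}$ is the top Chern class of a direct sum of bundles $\operatorname{Sym}^uS^\vee$ with $u\ge1$. Consider a general section of this sum. Its linear components cut out a subspace $V'\subset V$. The other components are general forms on V′ whose list of degrees contains $\mathbf d$, and so is not (2).

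The zero scheme is the Fano scheme of l-dimensional subspaces for these forms, and its expected dimension is δ. By the nonemptiness theorem, it is nonempty of dimension δ. The integral is its Plücker degree, which is positive. This proves the formula.

Finally, $L_j$ raises dimension by jl, so $h^\delta\cap R_{j+l}W$ has dimension $i-jl$. It vanishes if $i<jl$. ∎

**Proof of Theorem C.** Put $l_j=k-j+1+\lfloor i/j\rfloor$. Suppose $W\in CH_i(F_k)$ maps to zero in $CH_i(G_k)$. Then all $L_0^\alpha W$ vanish.

We show by induction on j that all $L_j^\alpha W$ vanish. By Lemma 2.1 and the induction hypothesis, $L_j^\alpha W$ is primitive. Its dimension is at most $i+j(k-j)<jl_j$, so Theorem 4.1 shows that it is zero. For $j=k$ this gives $W=0$, proving injectivity.

The sequence $t_m$ is increasing, so the expected dimension of $F_{k+i}$ satisfies $\delta(0,k+i)\ge\delta(1,k+i)\ge0$. Choose $T\in F_{k+i}$. Then $\operatorname{Gr}(k,T)\subset F_k$ contains a representative of every i-dimensional Schubert class of $G_k$. This proves surjectivity.

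Finally, for $m\ge1$,
$$t_m-t_{m-1}=\sum_a\binom{m+d_a-2}{m}\ge2. \tag{7}$$
If $n>t_{k+i}$ and $l=l_j$, then $j+l-1\le k+i$. The l summands $n-t_m$ in (1), read backwards, are then at least $1,3,\dots,2l-1$. Hence $\delta(j,l_j)\ge0$. ∎

## 5. Proof of Theorem A

Assume the hypotheses of Theorem A.

### 5.1. Numerical preliminaries

Since $kn=kt_k=\sum_ad_a\binom{k+d_a-1}{d_a}$, we have
$$N-\epsilon_k=\sum_a(d_a-2)\binom{k+d_a-1}{d_a}-k^2\ \ge\ \binom{k+2}3-k^2=\binom k3. \tag{8}$$
For $k\ge3$, we have $\epsilon_k\ge\binom{k+2}3$ and $n-s\ge\binom{k+2}2-1$. For $k=2$, the hypotheses give $\epsilon_2\ge5$ and $n-s\ge7$. So in all cases
$$N\ge2k+1,\qquad n-2k+1-s\ge4 .$$

By the Lefschetz theorem, X is connected, $H^1(X,\mathbb Q)=0$ and $CH^1(X)=\mathbb Qh$. By Roitman's theorem, it suffices to prove our statements with rational coefficients.

The expected dimension of $F_{k+1}$ is $N-2k-1\ge0$. Hence X contains a projective space $\operatorname{Gr}(k,T)\cong\mathbb P^k$, with $T\in F_{k+1}$. **Define o to be the class of a point on one such space.**

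**Lemma 5.1.** *For $1\le j<k$, we have $\delta(j,k+1-j)\ge0$. Consequently, primitive classes on $F_j$ of dimension less than $j(k+1-j)$ vanish.*

*Proof.* Put $l=k+1-j\ge2$. By (7) and the hypotheses, $t_m-t_{m-1}\ge3$ for $m\ge2$, and $t_k-t_{k-1}\ge4$. Since $n=t_k$,
$$\delta(j,l)=\sum_{m=j+1}^k(m-j)(t_m-t_{m-1})-l^2\ \ge\ 3\binom l2+(l-1)-l^2=\frac{(l-2)(l+1)}2\ge0 .$$
Now apply Theorem 4.1. ∎

### 5.2. Zero-cycles and part (3)

**Proposition 5.2.** *Every zero-cycle z of degree zero on X is primitive.*

*Proof.* All $L_0^\alpha z$ vanish. For $1\le j<k$, the class $L_j^\alpha z$ has dimension at most $j(k-j)<j(k+1-j)$. It vanishes by induction on j, using Lemmas 2.1 and 5.1. ∎

To prove part (3), take $j=j'=k$, $m=n$ and $\hat V=V$ in §3. Then K′ is the fibre square of the universal Fano scheme over $\mathcal E(V)$. The map σ is the inclusion of the fibre $X\times G_k$ of $K\to\mathcal E(V)$ over f.

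By taking closures, a generically defined Γ extends to a class ξ on K′, and $\Theta_\xi=\Gamma_*$. By Propositions 3.1(a) and 5.2, $\Gamma_*$ acts on zero-cycles of degree zero by a scalar λ′, namely the degree zero component of β. The Mumford–Roitman theorem, applied to $\Gamma-\lambda'\Delta_X$, gives $\lambda'=\lambda$. ∎

### 5.3. One-cycles and part (1)

**Lemma 5.3.** *If $W\in CH_1(X)$ is primitive, then $h\cdot W=0$.*

*Proof.* Apply (6) with $j=k$, $l=1$ and $\gamma=1$. The class $R_{k+1}W$ has dimension $1+(n-k-1)-t_k=-k$, so the left side is zero.

Put $y=c_1(S^\vee)$. The polynomial $\eta_{k,1}$ has degree n, and its integral is its coefficient of $y^{n-1}$. That coefficient is a positive multiple of
$$\sum_a\sum_{u=1}^{d_a}\frac1u\,c_1\big(\operatorname{Sym}^{d_a-u}U^\vee\big),$$
which is a positive multiple of h. ∎

**Proposition 5.4.** *If $W\in CH_1(X)$ and $\deg(h\cdot W)=0$, then $h\cdot W=0$.*

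*Proof.* We first subtract a combination of lines to make W primitive, and then treat those lines.

All $L_0^\alpha W$ vanish, because $CH^1(G_k)=\mathbb Qh$. So each $L_1^\alpha W$ is primitive, of dimension $k-\deg\alpha$. By Lemma 5.1, it vanishes when $\deg\alpha>0$. Put $\Omega=L_1W\in CH_k(F_1)$, and let x be the hyperplane class on $F_1$. Then
$$x\cap\Omega=L_1^xW=0. \tag{9}$$

Since $\delta(1,k)\ge0$, Theorem 4.1 gives $\Omega=L_1\zeta$, where
$$\zeta=c\,h^{\delta(1,k)}\cap R_{k+1}\Omega\in CH_0(F_{k+1}).$$
Write $\zeta=\sum a_u[T_u]$. Then $\Omega=\sum a_u[\mathbb P(T_u)]$, and (9) implies $\sum a_u=0$.

Choose a line $\ell_u$ and a point $z_u$ in each $\operatorname{Gr}(k,T_u)\cong\mathbb P^k$. The line $\ell_u$ is a pencil of hyperplanes in $\mathbb P(T_u)$, so $L_1[\ell_u]=[\mathbb P(T_u)]$. Thus
$$W'=W-\sum a_u[\ell_u]$$
has degree zero and satisfies $L_1W'=0$. The first part of the proof, applied to W′, shows that all $L_0^\alpha W'$ and $L_1^\alpha W'$ vanish.

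For $2\le j<k$, the class $L_j^\alpha W'$ has dimension at most $1+j(k-j)<j(k+1-j)$. By induction, using Lemmas 2.1 and 5.1, W′ is primitive. Lemma 5.3 now gives
$$h\cdot W=\sum a_u[z_u].$$

On $\operatorname{Gr}(k,T_u)$, the class $c_k(U^\vee)$ is the class of a point. Therefore
$$\sum a_u[z_u]=c_k(U^\vee)\cap L_k\zeta .$$
By (5), with $(j,j',m)=(1,k,k+1)$, we have $L_k\zeta=R_k^\beta\Omega$ for some β. On $G_{1,k}$ we have $c_k(U^\vee)=x\,c_{k-1}((U/A)^\vee)$. With $\beta'=\beta\,c_{k-1}((U/A)^\vee)$, it follows from (9) that
$$h\cdot W=c_k(U^\vee)\cap R_k^\beta\Omega=R_k^{\beta'}(x\cap\Omega)=0 .\qquad∎$$

Let $\ell\subset X$ be a line with $h\cdot\ell=o$. For any one-cycle C, apply the proposition to $C-\deg(h\cdot C)\,\ell$. This gives
$$h\cdot C=\deg(h\cdot C)\,o .$$
Since $CH^1(X)=\mathbb Qh$, the first assertion of part (1) follows. If z is a point on an irreducible rational curve C, then also $h\cdot C=\deg(h\cdot C)[z]$, so $[z]=o$. ∎

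### 5.4. Part (2)

Divisor classes and Chern classes of X are restrictions of classes on $G_k$, since $c(T_X)=c(T_{G_k})/c(\mathcal E(U))$. So it is enough to treat $CH^N(G_k)$.

**The case $k\ge3$.** By (8), $2N>N+\epsilon_k=\dim G_k$. The hard Lefschetz theorem on $G_k$ gives $CH^N(G_k)=h\cdot CH^{N-1}(G_k)$. Now apply part (1).

**The case $k=2$.** Put $b=p_*(y\,\eta_{2,1})\in CH^4(G_2)$, where $p:G_{2,3}\to G_2$ and $y=c_1(S^\vee)$. The class
$$b\cap[X]=p_*\iota_*(y\cap0^!p^*[X])$$
is supported on the image of $F_{2,3}$ in X. This image is covered by lines, so all its points have class o. Together with part (1), this shows that every degree N element of the ideal $(h,b)$ restricts to a multiple of o.

We compute b modulo h. The Chern roots of U may then be written $\pm x$. By Lemma 2.3, b is the coefficient of $y^{n-1}$ in
$$y\,\eta_{2,1}\cdot(y^2-x^2).$$
This polynomial has degree n+3. It is a positive constant times a power of y times at least two factors $y^2-wx^2$, each with $w>0$. Its coefficient of $y^{n-1}$ is therefore a positive multiple of $x^4=c_2(U)^2$.

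Hence $(h,b)=(h,c_2^2)$. The ring $CH^*(G_2)$ is generated by h and $c_2$, and $N\ge5$. So this ideal contains $CH^N(G_2)$. This completes the proof of Theorem A. ∎

## 6. Proof of Theorem B

Now $\mathbf d=(3)$, $k=r+1\ge3$ and $n=\binom{k+2}2$.

### The action of Ψ

Take $j=j'=k$ and $m=k+1$ in §3. Let $u,u'\in T^\vee$ be equations of U and U′. The cubics proportional to $u^2u'$ form a line subbundle $B\subset K$ contained in K′. Put $\Theta=\Theta_{[B]}$. The zero scheme in (3) is
$$\Gamma=\{(U,U',T): f|_T\in\mathbb C\,u^2u'\}.$$
The rank of $K/B$ and the relative dimension of $Z_F\to X$ both equal n−1. So Θ maps zero-cycles to zero-cycles.

On the diagonal, B is spanned by $u^3$. The graded pieces of $K/B$ there are
$$\operatorname{Sym}^2U^\vee\otimes S^\vee\qquad\text{and}\qquad U^\vee\otimes(S^\vee)^{\otimes2}.$$
Hence
$$\int_{G_1}\chi_{[B]}=\int_{\mathbb P^{n-1}}y^{\binom{k+1}2}(2y)^k=2^k .$$
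Propositions 3.1(b) and 5.2 give $\Theta z=(-2)^kz$ for every zero-cycle z of degree zero.

We next identify Θ with $\Psi_*$. For $U\in X$, consider
$$\phi_U:V/U\to\operatorname{Sym}^2U^\vee,\qquad v\mapsto(\partial_vf)|_U .$$
The dimension of the source exceeds that of the target by one. Moreover, $u^2$ divides $f|_T$ exactly when $T/U\subset\ker\phi_U$.

Let $X^\circ$ be the open set where $\ker\phi_U$ is a line $T/U$ and $f|_T\ne0$. For general f, it is the dense open set on which Voisin's construction applies [V1], and Ψ is a morphism there. For $U\in X^\circ$, the fibre $\Gamma_U$ is a reduced point: linear equations determine first T and then $U'=\Psi(U)$. Thus $\Theta[U]=[\Psi(U)]$. Points of $X^\circ$ generate $CH_0(X)$, so $\Theta=\Psi_*$.

For arbitrary $U\in X$, the fibres of $\Gamma_U\to\mathbb P(\ker\phi_U)$ are points or copies of $\mathbb P^k$. This map has a section over every line. Indeed, if $f|_T$ is generically nonzero along the line, the residual subspace gives a rational section, which extends. Otherwise take $U'=U$. So $\Gamma_U$ is rationally chain connected.

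The class $\Theta[U]$ has degree one and is pushed forward from $\Gamma_U$. Therefore $\Psi_*[U]=[U']$ for every $(U,U',T)\in\Gamma$. Taking $T\in F_{k+1}$ and $U=U'\subset T$ gives $\Psi_*o=o$. This proves part (1). It also gives
$$[U']-o=(-2)^k\big([U]-o\big)\qquad\text{for all }(U,U',T)\in\Gamma. \tag{10}$$

### Fixed points and indeterminacy

By part (1), a fixed point of Ψ has class o. A point in the closure of the fixed locus is rationally equivalent to a zero-cycle of degree one supported on the fixed locus. So it also has class o.

We claim that **every point $U\notin X^\circ$ has class o**. This covers the indeterminacy locus.

If U lies in some $T\in F_{k+1}$, then it lies on a line in X, and Theorem A(1) applies. Otherwise $\mathbb P(\ker\phi_U)$ has positive dimension, and taking the residual subspace defines a morphism
$$\mathbb P(\ker\phi_U)\to X,\qquad T\mapsto U'.$$

* If this morphism is nonconstant, some U′ lies on a rational curve. Then $[U']=o$, and (10) gives $[U]=o$.
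* If it is constant, choose two distinct $T_1,T_2$. Then $U'\subset T_1\cap T_2=U$, so $U'=U$. Again (10) gives $[U]=o$.

This proves part (2).

### Products with arbitrary cycles

On $X^\circ$ there is an exact sequence
$$0\to S\to V/U\to\operatorname{Sym}^2U^\vee\to0,$$
with S a line bundle. It gives $c_1(S)=-kh$. Let $p_i$ be the i-th power sum of the Chern roots of $U^\vee$, so that $p_1=h$. Taking Chern characters gives, on $X^\circ$ and for $i\ge2$,
$$\big(k+2^{i-1}+(-1)^i\big)p_i+\frac12\sum_{v=1}^{i-1}\binom iv p_vp_{i-v}+(-kh)^i=0 .$$
The coefficient of $p_i$ is positive. By induction, $p_i|_{X^\circ}\in\mathbb Qh^i$ for all i.

Every $\gamma\in CH^i(G_k)$ therefore restricts on X to a multiple of $h^i$ plus a class supported on $X\setminus X^\circ$. For $i\ge1$ and $W\in CH_i(X)$, the product of W with the first summand lies in $\mathbb Qo$ by Theorem A(1). Its product with the second is supported on $X\setminus X^\circ$, where every point has class o. This proves part (3). ∎
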